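\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Loc}{Loc}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\Yp}{Y^{\rm ph}}
\newcommand{\negl}{\mathrm{negl}}

\title{Mehler kernel theories beyond perturbation theory\\[2mm]
\large Construction of the four-dimensional Grosse-Wulkenhaar model}
\author{Claude}
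\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the real Grosse-Wulkenhaar $\phi^{\star4}$ model on four-dimensional Moyal space as a
probability measure, at finite noncommutativity, for every oscillator frequency $\Omega>0$ and small
coupling. All Schwinger functions converge when the ultraviolet cutoff is removed, and the limit is
not Gaussian. The bare frequency tends to the self-dual value and the bare coupling to a finite
positive limit, so that the model is asymptotically safe in the non-perturbative sense. The proof is a
renormalization group for holomorphic functions on operator norm balls.
\end{abstract}

{\footnotesize\tableofcontents}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In \cite{KRV} the Feynman amplitudes of the Grosse-Wulkenhaar model were expressed, for any frequency
$\Omega$ of its Mehler propagator, through a polynomial invariant of ribbon graphs. In four
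dimensions the series formed by these amplitudes is renormalizable to all orders \cite{GW,RVW}, and
its flow is unusually tame. At one loop $\Omega$ is driven to the self-dual value $1$ while the
coupling stays bounded \cite{GWbeta}. At $\Omega=1$ the beta function vanishes to all orders
\cite{DGMR}. It has been expected ever since that the model exists beyond perturbation theory, which
would make it an interacting, just renormalizable bosonic field theory in four dimensions. This goal
is set out in \cite{DGMR} and stated as a conjecture in \cite{SWW}.

Two groups of results go in this direction, both at $\Omega=1$. In two dimensions, where the model is
superrenormalizable, it was constructed by the loop vertex expansion \cite{Wang} and by stochastic
quantization \cite{SWW}. In four dimensions the planar sector, which is the limit of infinite
noncommutativity, was solved exactly \cite{GWsd,GHW}, and a formula for each higher genus has been
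proposed \cite{HLW}. The sum over genera diverges, however, so these formulas do not define a measure.
For $\Omega\ne1$ the exact methods do not apply at all, since the propagator no longer conserves the
matrix indices.

Here we prove the conjecture at small coupling, for the real field and for every $\Omega>0$
(theorem \ref{main}). The starting point is the following observation. In the matrix base, the free
field at scale $K$ is a random matrix of size about $K^2$. Its operator norm is of order $\sqrt K$,
except with exponentially small probability. It can therefore be treated as a bounded variable. We
measure an effective action by the supremum of the operator norm of its gradient over a complex ball.
One step of the renormalization group is then a contraction argument for a Langevin equation, which
handles all topologies at once. Power counting follows from unitary invariance, once the oscillator
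operators are themselves treated as matrix variables. Large fields are controlled by a maximum
principle. Finally an exact Ward identity bounds the flow at $\Omega=1$, and the general flow is
compared with this one.

Several ingredients are borrowed. Integrating out rows and columns is the renormalization group of
\cite{BZJ}; see \cite{KKT} for a version on a noncommutative space. The Ward identity is that of
\cite{DGMR}, and lemma \ref{ward} is a finite size form of the formula of \cite{GWsd} for the
four-point function. Controlling a flow through the Ward identities of a reference model is the
strategy used for Luttinger liquids \cite{BM}. The subtraction of the linear process in a Langevin
equation comes from \cite{DPD}, bounds by the maximum principle from \cite{MW}, and the use of
Langevin dynamics and operator norms for convex matrix models from \cite{GS}.

Section \ref{s1} defines the model and states the theorem. Section \ref{s2} is an algebraic
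preliminary on invariant functions of matrices and contains the power counting. Section \ref{s3}
treats large fields and the integration of one slice. The renormalization group is defined in section
\ref{s4}, and its flow is bounded in section \ref{s5}. The cutoff is removed in section \ref{s6}.

\section{The model}\label{s1}

\subsection{The action functional}

On Moyal space with parameter $\theta>0$, the action of the real field $\phi$ is
\[
\int d^4x\,\Big(\tfrac12\phi\big(-\nabla^2+4\Omega^2\theta^{-2}x^2+m_{\rm ph}^2\big)\phi
+\tfrac{g_{\rm ph}}4\phi^{\star4}\Big).
\]
The matrix base \cite{GBV,GW} turns $\star$ into the matrix product. It identifies real tempered
distributions with Hermitian matrices $(\phi_{\alpha\beta})_{\alpha,\beta\in\mathbb N^2}$ whose
entries are polynomially bounded. We call $|\alpha|=\alpha_1+\alpha_2$ the \emph{level} of $\alpha$.
Let $\mathsf a_1,\mathsf a_2$ be the annihilation operators on $\ell^2(\mathbb N^2)$, and put
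\[
\mathsf E=\sum_i\mathsf a_i^\dagger\mathsf a_i+1+\mu,\qquad
D\phi=\mathsf E\phi+\phi\mathsf E,\qquad
H\phi=\sum_i(\mathsf a_i\phi\mathsf a_i^\dagger+\mathsf a_i^\dagger\phi\mathsf a_i),\qquad
\Delta_\omega=D-\omega H .
\]
With $\langle\phi,\psi\rangle=\Tr\phi\psi$, and after a constant rescaling of the field, the action
is $\frac12\langle\phi,\Delta_\omega\phi\rangle+\frac\lambda4\Tr\phi^4$, where
\[
\omega=\frac{1-\Omega^2}{1+\Omega^2},\qquad \mu=\frac{\theta m_{\rm ph}^2}{4(1+\Omega^2)},\qquad
\lambda=\frac{g_{\rm ph}}{16\pi^2(1+\Omega^2)^2}.
\]
Thus $\Omega>0$ means $|\omega|<1$, the self-dual point is $\omega=0$, and $\Delta_\omega^{-1}$ is
the Mehler kernel.

Let $\cH(k)$ be the span of the levels $\le k$, $P_k$ the projection on it, and $\mathbb M(k)$ the
space of complex matrices on it. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the
Hilbert-Schmidt norm. Linear maps and gradients on $\mathbb M(k)$ are always compressed to
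$\mathbb M(k)$.

The maps $H$ and $D^{-1}\psi=\int_0^\infty e^{-t\mathsf E}\psi e^{-t\mathsf E}dt$ are completely
positive, and $H(1)\le2\mathsf E$. Hence $D^{-1}H$ is a contraction of $\mathbb M(k)$ for the
operator norm. It is symmetric for $\langle\cdot,D\,\cdot\rangle$, so that as quadratic forms
\begin{equation}\label{HD}
\pm H\le D .
\end{equation}

\subsection{The main theorem}

For an integer cutoff $\Lambda$, let $\mathbf P_\Lambda$ be the probability measure on Hermitian
matrices $\phi\in\mathbb M(\Lambda)$ with density proportional to
\begin{equation}\label{bare}
\exp\Big(-Z_\Lambda\big[\tfrac12\langle\phi,\Delta_{\omega_\Lambda}\phi\rangle
+\sigma_\Lambda\Tr\phi^2\big]-\tfrac14Z_\Lambda^2\lambda_\Lambda\Tr\phi^4\Big).
\end{equation}

\begin{thm}\label{main}
Let $|\omega_0|<1$ and $\mu\ge0$. There are $\lambda_*,C,c>0$ such that, for
$0<\lambda<\lambda_*$, one can choose the bare parameters
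$Z_\Lambda,\sigma_\Lambda,\omega_\Lambda,\lambda_\Lambda$ with the following properties as
$\Lambda\to\infty$.
\begin{enumerate}
\item[(i)] \emph{Existence.} There is a probability measure $\mathbf P$ on
$\mathcal S'(\mathbb R^4)$ such that, for each $k$, the law of $P_k\phi P_k$ under
$\mathbf P_\Lambda$ converges in total variation to its law under $\mathbf P$. All Schwinger
functions converge, as tempered distributions, to those of $\mathbf P$.
\item[(ii)] \emph{Asymptotic safety.} The bare coupling $\lambda_\Lambda$ converges to a limit in
$[\lambda/C,C\lambda]$, and $|\omega_\Lambda|\le C|\omega_0|\Lambda^{-c\lambda}$.
\item[(iii)] \emph{Non-triviality.} Let $f$ be a Hermitian matrix with finitely many non-zero entries.
Under $\mathbf P$ the variable $\langle f,\phi\rangle$ is centered, and its second and fourth
cumulants are
\[
\langle f,\Delta_{\omega_0}^{-1}f\rangle+O_f\big(\lambda|\log\lambda|^C\big)
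\qquad\text{and}\qquad
-6\lambda\Tr\big(\Delta_{\omega_0}^{-1}f\big)^4+O_f\big(\lambda^2|\log\lambda|^C\big).
\]
In particular $\mathbf P$ is not Gaussian.
\end{enumerate}
\end{thm}

By (iii), $\omega_0$, $\mu$ and $\lambda$ are the renormalized parameters to leading order.

\subsection{Scales and constants}

Fix $|\omega_0|<\omega_*<\omega_1<\omega_2<1$. Four numbers are chosen in this order: $\eta$ small,
a large integer $M$ which is a fifth power, $\delta$ small, and $\lambda$ small. Constants written
$C_0$ depend only on $\omega_*,\omega_1,\omega_2,\mu,\eta$. Constants written $C,c$ may also depend on
$M$ and $\delta$. No constant depends on $\lambda$, on the scale or on the cutoff.

Let $K_0$ be the least multiple of $2M$ larger than $(\log\lambda)^2$. Put
\[
K_j=M^jK_0,\qquad r_j=\delta\sqrt{K_j},\qquad
V_j=\cH(M^{-2/5}K_j)\ \subset\ I_j=\cH(K_j/2)\ \subset\ \cH_j=\cH(K_j).
\]
At scale $j$ the field is a matrix on $\cH_j$, its law is compared with the true one on $I_j$, and
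the oscillator operators are allowed to vary on $V_j$.

A quantity is \emph{negligible} at scale $j$, written $\negl$, if it is $O(e^{-cK_j})$. By the choice
of $K_0$, it remains negligible after multiplication by fixed powers of $K_j$ and $1/\lambda$.

Given $\Lambda\ge K_1$, we define $J$ by $K_J\le\Lambda<K_{J+1}$. At this top scale only, $\cH_J$
means $\cH(\Lambda)$, and the remainder $R$ introduced below is zero.

\section{Invariant functions of matrices}\label{s2}

\subsection{Basics}

A \emph{background} is a family $Y=(E,a_1,a_2,b_1,b_2)$ of matrices indexed by $\mathbb N^2$. The
physical one is $\Yp=(\mathsf E,\mathsf a,\mathsf a^\dagger)$. We define $D_Y$, $H_Y$ and
$\Delta_{\omega,Y}$ by substituting $Y$ for $\Yp$.

Let $\cY_j(t)$ be the set of backgrounds which agree with $\Yp$ outside the block $V_j\times V_j$,
and whose parts $E',a',b'$ in this block satisfy
\[
\|E'\|<t\eta K_j,\qquad \|\xi\cdot a'\|,\ \|\xi\cdot b'\|<t\sqrt{\eta K_j}
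\quad\text{for all unit vectors }\xi\in\mathbb C^2 .
\]
For $M$ large, $\Yp\in\cY_j(\frac14)$ and $\cY_{j-1}(3)\subset\cY_j(\frac14)$. Let
\[
\cD_j(t)=\{\Phi\in\mathbb M(K_j):\|\Phi\|<tr_j\}\times\cY_j(t).
\]
A point is \emph{real} if $\Phi$ and $E$ are Hermitian and $b_i=a_i^\dagger$. Two groups act on
$\cD_j(t)$. The unitary group of the span of all levels of $V_j$ but the top one acts by simultaneous
conjugation. The group $U(2)$ acts by conjugation with its Fock representation, combined with the
rotation of the index $i$ for which $\Yp$ is fixed.

\begin{defn}
$\cF_j$ is the space of holomorphic functions $R(\Phi,Y)$ on $\cD_j(1)$ which are invariant under
both groups, are even in $\Phi$, vanish at $\Phi=0$, and have finite norm
\[
\|R\|_j=(r_jK_j)^{-1}\sup_{\cD_j(1)}\|\nabla R\| .
\]
The gradient is taken in $\Phi$, with respect to $\langle\cdot,\cdot\rangle$. We write
$\|R\|_{j,2}$ when the supremum is over $\cD_j(2)$. We say that $R$ is \emph{real} if it is real at
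real points.
\end{defn}

The \emph{local terms} at scale $j$ are
\[
O_1=K_j\Tr\Phi^2,\qquad O_2=\Tr E\Phi^2,\qquad O_3=-\sum_i\Tr\Phi a_i\Phi b_i,\qquad
O_4=\tfrac14\Tr\Phi^4 .
\]
Let $\alpha=(0,0)$, $\beta=(0,1)$, $\alpha'=(1,0)$, $\beta'=(1,1)$. In the Taylor series of
$R(\Phi,\Yp)$, consider the coefficients of
\[
\Phi_{\alpha\beta}\Phi_{\beta\alpha},\qquad \Phi_{\alpha'\beta'}\Phi_{\beta'\alpha'},\qquad
\Phi_{\beta\alpha}\Phi_{\alpha'\beta'},\qquad
\Phi_{\alpha\beta}\Phi_{\beta\beta'}\Phi_{\beta'\alpha'}\Phi_{\alpha'\alpha},
\]
each averaged with the coefficient of the transposed monomial. For $O_1,\dots,O_4$ they are
$(2K_j,2K_j,0,0)$, $(3+2\mu,5+2\mu,0,0)$, $(0,0,-1,0)$ and $(0,0,0,1)$. So there is a unique
combination
\[
\Pi R=\mathsf m(R)\,O_1+z(R)\,O_2+w(R)\,O_3+g(R)\,O_4
\]
with the same four coefficients as $R$. If $R$ does not depend on $a,b$, then $w(R)=0$, by invariance
under a change of phase of the basis vector $\alpha$.

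\begin{lemma}\label{procesi}
Let $n\ge9$, and let $U$ be a polynomial of degree at most $9$ in six $n\times n$ matrices, invariant
under unitary conjugation. Then $U$ is a unique linear combination of products
$\tr w_1\cdots\tr w_s$, where $\tr=\frac1n\Tr$ and the $w_i$ are non-empty cyclic words of total
length at most $9$. The coefficients are bounded by an absolute constant times the supremum of $|U|$
on matrices of norm at most one.
\end{lemma}

\begin{proof}
These products span the invariants, and they are linearly independent on matrices of size at least
$9$ \cite{Procesi}. Evaluate $U$ on matrices $(x\otimes1_k)\oplus0$, with $x$ of size $9$ and
$k=\lfloor n/9\rfloor$. Each normalized trace is that of $x$ multiplied by $9k/n\in[\frac12,1]$. The
bound now follows from the equivalence of norms on a fixed finite-dimensional space.
\end{proof}

\subsection{Localization}

\begin{prop}\label{loc}
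Let $R\in\cF_j$. Let either $k=K_{j-1}$ with $j\ge1$ and $Y\in\cY_{j-1}(2)$, or $k=2$ and $Y=\Yp$.
Put $K=K_j$ and $\varrho=k/K$. There are numbers $|c_i|\le C_0\|R\|_j$, linear in $R$ and independent
of $Y$, such that
\[
\Loc R=c_0K\Tr\Phi^2+c_1\Tr E\Phi^2+\sum_i\Tr\big(c_2\Phi^2b_ia_i+c_3\Phi^2a_ib_i
+c_4\Phi a_i\Phi b_i\big)+c_5\delta^{-2}\Tr\Phi^4
\]
satisfies, for $\Phi\in\mathbb M(k)$ with $\|\Phi\|\le2\delta\sqrt k$,
\[
\|P_k\nabla(R-\Loc R)P_k\|\le C_0\,\varrho^{1/5}\,\|R\|_j\,\delta k^{3/2}.
\]
For real $R$ the $c_i$ may be taken real. If $R$ does not depend on $a,b$, then $c_2=c_3=c_4=0$.
\end{prop}

\begin{proof}
We measure gradients in units of $\|R\|_jr_jK$. The error allowed is then $O(\varrho^{17/10})$.

\emph{Cutting the background.} Let $v=\varrho^{2/5}K$, so that $k\ll v\le M^{-2/5}K$. Choose nine
levels $v_1<\dots<v_9$ in $[v/2,v-2]$. Let $Y_s$ be the part of $(a,b)$ which links level $v_s$ to
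level $v_s+1$. Its norm is at most $C_0\sqrt v$. The function $\nabla R(\Phi,Y-\sum_st_sY_s)$ is
therefore holomorphic and bounded by $1$ for $|t_s|\le\varrho^{-1/5}/C_0$. By Cauchy's estimate, its
mixed difference over $t\in\{0,1\}^9$ is $O(\varrho^{9/5})$. Up to this error, $\nabla R(\Phi,Y)$ is
a signed sum of the gradients at $Y^T=Y-\sum_{s\in T}Y_s$, with $T$ non-empty. It suffices to treat
one of them.

We have $Y^T=y\oplus y'$, where $y$ acts on $\cH(v_{\min T})$ and $y'$ is independent of $Y$. The
dimension $n$ of this space is at least $v^2/8$, so that
\begin{equation}\label{rank}
\dim\cH(k)/n\le C_0\varrho^{6/5}.
\end{equation}

\emph{Expansion.} Freeze $y'$ and let $\Phi$ and $y$ be arbitrary matrices on $\cH(v_{\min T})$. Then
$R$ is invariant under the full unitary group of this space. Use the variables $\Phi/r_j$,
$2E/\eta K$, $2a_i/\sqrt{\eta K}$, $2b_i/\sqrt{\eta K}$. On their unit balls $R$ is holomorphic, and
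$|R|\le nr_j^2K\|R\|_j$. At the point of interest they all have norm $O(\varrho^{1/5})$. Replacing
$R$ by its Taylor polynomial of degree $9$ thus changes the gradient by $O(\varrho^{9/5})$. By lemma
\ref{procesi}, this polynomial is $nr_j^2K\|R\|_j$ times a combination of products of normalized
traces, with bounded coefficients. In our units, the gradient of such a product is a sum of terms,
each equal to a cyclic derivative of one word multiplied by the other traces.

\emph{Power counting.} Give weight $\frac12$ to $\Phi,a,b$ and weight $1$ to $E$. Above level $k$
each letter changes the level by at most one. So a word applied to $\cH(k)$ only sees levels
$\le k+10$, where a normalized letter of weight $p$ has norm $O(\varrho^p)$. A word of weight $p$
which contains $\Phi$ has therefore a compressed cyclic derivative $O(\varrho^{p-1/2})$. By
\eqref{rank}, its normalized trace is $O(\varrho^{p+6/5})$. Traces without $\Phi$ are $O(1)$.
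\begin{itemize}
\item A product with at least two traces containing $\Phi$ contributes $O(\varrho^{1/2+6/5})$.
\item A product with a single such trace, of weight at least $\frac52$, contributes $O(\varrho^2)$.
\item In the other products the word containing $\Phi$ has weight between $1$ and $2$. In the traces
without $\Phi$ we replace $Y$ by $\Yp$. This is a perturbation of rank $O(\dim\cH(k))$, so it costs
$O(\varrho^{1/2+6/5})$.
\end{itemize}
What is left is a combination of single traces of weight at most $2$, of positive even degree in
$\Phi$, with coefficients independent of $Y$.

\emph{Symmetry.} Averaging this combination over $U(2)$ preserves the error bound, and leaves only the
six terms of $\Loc R$. For real $R$, averaging with the complex conjugate makes the coefficients real.
If $R$ does not depend on $a,b$, these letters never occur.
\end{proof}

For real $R\in\cF_j$, take $k=K_{j-1}$ and define on $\cD_{j-1}(2)$
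\[
\cL R=R-c_2\Tr\Phi^2\Big(\sum_ib_ia_i-E+1+\mu\Big)-c_3\Tr\Phi^2\Big(\sum_ia_ib_i-E-1+\mu\Big).
\]
Both brackets vanish at $\Yp$. So $\cL R$ is the restriction of $R$ when $Y=\Yp$, and for all $Y$
when $R$ does not depend on $a,b$.

\begin{cor}\label{contract}
(a) For $R\in\cF_j$, the numbers $|\mathsf m(R)|$, $|z(R)|$, $|w(R)|$, $\delta^2|g(R)|$ and
$\|\Pi R\|_{j,2}$ are at most $C_0\|R\|_j$.

(b) If $R$ is real and $\Pi R=0$, then $\Pi\cL R=0$ and
$\|\cL R\|_{j-1,2}\le C_0M^{-1/5}\|R\|_j$.
\end{cor}

\begin{proof}
(a) Use proposition \ref{loc} with $k=2$. The bounds are clear for $\Loc R$ at $\Yp$, and they hold
for $R-\Loc R$ by Cauchy's estimate.

(b) $\Pi\cL R=0$ because $\Pi$ only sees $\Yp$. We have $\cL R=L+\rho$, where $L$ is a combination of
local terms and $\rho=R-\Loc R$ satisfies $\|\rho\|_{j-1,2}\le C_0M^{-1/5}\|R\|_j$. Hence
$L=-\Pi\rho$, and (a) applies at scale $j-1$.
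\end{proof}

We require $C_0M^{-1/5}\le\frac18$ in (b).

\section{Effective measures and fluctuation integrals}\label{s3}

\subsection{Large fields}

Fix an odd function $\chi\in C_c^\infty(\mathbb R)$ with $|\chi|\le\frac12$ and $\chi(x)=x$ for
$|x|\le\frac14$. For Hermitian $\Phi$ put $\chi_j(\Phi)=r_j\chi(\Phi/r_j)$. For real data, the
\emph{action} at scale $j$ is
\[
A(\Phi)=S_{\omega,m}(\Phi,Y)+R(\chi_j(\Phi),Y),\qquad S_{\omega,m}=O_2+\omega O_3+mO_1+O_4 .
\]
On $\|\Phi\|\le r_j/4$ it equals $S_{\omega,m}+R$, and this formula defines it for complex data.

By the Fourier representation of $\chi$ and Duhamel's formula, the derivative of $\chi_j$ is bounded
both for $\|\cdot\|$ and for $\|\cdot\|_2$. Its second derivative in a direction $h$ has trace norm
at most $C\|h\|_2^2/r_j$. By Cauchy's estimate, the derivative of $\nabla R$ at $\|\Phi\|\le r_j/2$
is bounded by $2K_j\|R\|_j$ for the operator norm. At a real point this derivative is symmetric, so
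the same bound holds for $\|\cdot\|_2$. Hence, for all Hermitian $\Phi$ and $h$,
\begin{equation}\label{chi}
\|\nabla(R\circ\chi_j)\|\le C_0r_jK_j\|R\|_j,\qquad
|d^2(R\circ\chi_j)(h,h)|\le C_0K_j\|R\|_j\|h\|_2^2 .
\end{equation}

\begin{defn}
Let $\cB$ be the box of the points $x=(\ell,\omega,m)\in\mathbb R^3$ with
\[
|\ell-\log\lambda|\le\tfrac1{100}|\log\lambda|,\qquad|\omega|\le\omega_*,\qquad|m|\le\lambda^{3/4}.
\]
A \emph{state} at scale $j$ is a pair $s=(x,R)$, with $x\in\cB$ and $R\in\cF_j$ real, such that
$\Pi R=0$ and $\|R\|_j\le\lambda^{3/4}$. Its coupling is
$u=e^\ell\in[\lambda^{1.01},\lambda^{0.99}]$. Its measure $\nu_j[s]$, in a real background $Y$, is the
probability measure proportional to $e^{-A(\Phi)/u}d\Phi$ on the Hermitian matrices of $\cH_j$.

The state is \emph{self-dual} if $\omega=0$ and $R$ does not depend on $a,b$. A background is
\emph{standard} if it is $\Yp$, or if the state is self-dual and $Y\in\cY_j(1)$ is obtained from
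$\Yp$ by replacing $\mathsf E$ with a larger real diagonal matrix.
\end{defn}

\begin{lemma}\label{large}
In a standard background, the $L^p(\nu_j[s])$ norm of $\|\Phi\|$ is at most
$C\lambda^{1/4}\sqrt{K_j+p}$ for all $p\ge3$. In particular
$\|\Phi\|\le C\lambda^{1/4}\sqrt{K_j}$ except with negligible probability.
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_{\omega,Y}$. Consider the stationary processes
\[
d\Phi=-\nabla A\,dt+\sqrt{2u}\,dB,\qquad dX=-\Delta X\,dt+\sqrt2\,dB,
\]
driven by the same Hermitian Brownian motion. The difference $\psi=\Phi-\sqrt uX$ satisfies
\[
\dot\psi=-\Delta\psi-2mK_j\Phi-\Phi^3-\nabla(R\circ\chi_j).
\]
For almost every $t$, the derivative of $\|\psi\|$ is $\pm(e,\dot\psi e)$, where $e$ is a unit vector
with $\psi e=\pm\|\psi\|e$. Since $H$ is positive and $H(1)\le2\mathsf E$, we have
$\pm(e,(\Delta\psi)e)\ge0$. Moreover $\pm(e,\Phi^3e)\ge\frac34\|\psi\|^3-Cu^{3/2}\|X\|^3$. With
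\eqref{chi} and Young's inequality this gives
\[
\frac d{dt}\|\psi\|\le-\tfrac12\|\psi\|^3+Cb^3,\qquad b=\sqrt u\,\|X\|+\lambda^{1/4}\sqrt{K_j}.
\]
Therefore $\frac1{p-2}\frac d{dt}\|\psi\|^{p-2}\le-\frac14\|\psi\|^p+(Cb)^p$. Take expectations and
average over a long time. Since $\Phi$ and $X$ are stationary, the $L^p$ norm of $\|\Phi\|$ is at
most $C$ times that of $b$.

It remains to bound $X$. By \eqref{HD} its covariance is at most $(1-\omega_*)^{-1}D^{-1}$, so by
Jensen's inequality we may take the covariance $D^{-1}$, for which the entries are independent. The
entries with $\max(|\alpha|,|\beta|)$ of order $2^n$ form a matrix of size $O(4^n)$ with variances
$O(2^{-n})$. Its expected norm is $O(2^{n/2})$, by the standard bound for Gaussian matrices. Summing
over $n$ and using Gaussian concentration, the $L^p$ norm of $\|X\|$ is at most $C\sqrt{K_j+p}$. The
last assertion is Markov's inequality with $p=K_j$.
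\end{proof}

\subsection{The Dirichlet propagator}

Fix $j\ge1$ and write $K'=K_{j-1}$. We work on an ambient space $\cH^\sharp$ which is either $\cH_j$
or $\cH_{j-1}$. In both cases $A$ is the action at scale $j$, restricted to $\cH^\sharp$. Let $P$ be
the projection on $I_{j-1}$, and let $Q\Phi=\Phi-P\Phi P$ be the projection on the fluctuation modes.
Let $Y^0$ be the compression of $\Yp$ to $\cH^\sharp\ominus V_{j-1}$. Put
\[
\Gamma=D_{Y^0}^{-1}Q,\qquad\cT=\Gamma H_{Y^0}.
\]

\begin{lemma}\label{dirichlet}
As maps for the operator norm, with an absolute constant $C_1$,
\[
\|\cT^n\|\le2(n+2),\qquad\|\Gamma\|\le C_1/K',\qquad
\|\Gamma(\Delta_{\omega,Y}-\Delta_{\omega,Y^0})\|\le C_1\sqrt\eta
\]
for $Y\in\cY_{j-1}(3)$ and $|\omega|\le1$.
\end{lemma}

\begin{proof}
$H_{Y^0}$ is the sum of two completely positive maps. One raises both levels of a matrix unit by one,
and the other lowers both. Expand $\cT^n$ over the $2^n$ resulting paths. The $n$ projections $Q$
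along a path reduce to a single one, $\Phi\mapsto\Phi-P_{K'/2-h}\Phi P_{K'/2-h}$, applied at the
start. Here $h\in[-n,1]$ is the minimum of the $n$ successive displacements. This projection has norm
at most $2$. With it removed, the sum over the paths of given $h$ is completely positive and dominated
by $((D_{Y^0}+\varepsilon)^{-1}H_{Y^0})^n$, where $\varepsilon\downarrow0$ is a regulator. Since
$H_{Y^0}(1)\le2E^0$, the latter map sends $1$ to a matrix $\le1$. Each of the $n+2$ sums thus has
norm at most one.

Next write $Q\Phi=P^\perp\Phi+P\Phi P^\perp$ and $\Gamma\Phi=\int_0^\infty e^{-tE^0}(Q\Phi)e^{-tE^0}dt$.
As $E^0\ge K'/2$ on the range of $P^\perp$, we get $\|\Gamma\|\le C_1/K'$. Using
$x^{1/2}e^{-tx}\le t^{-1/2}e^{-tx/2}$, and $E^0\le K'$ on the range of $P$, we also get
\[
\|\Gamma((E^0)^{1/2}\Phi)\|+\|\Gamma(\Phi(E^0)^{1/2})\|\le C_1K'^{-1/2}\|\Phi\| .
\]
The components of $Y-Y^0$ have norm $O(\eta K')$ for $E$ and $O(\sqrt{\eta K'})$ for $a,b$. Each of
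$a^0_i,b^0_i$ is the product of $(E^0)^{1/2}$, on either side, with an operator of norm $O(1)$. The
last bound follows.
\end{proof}

\subsection{Holomorphic effective actions}

For real data, $\tau\ne0$ and Hermitian $\varphi$ on $I_{j-1}$, define the effective action by
\[
e^{-W(\varphi)/\tau^2}=\int e^{-A(\varphi+\zeta)/\tau^2}d\zeta ,
\]
where $\zeta$ runs over the Hermitian matrices on $\cH^\sharp$ with $Q\zeta=\zeta$. Let $\mathcal P$
be the complex domain
\[
|\tau|<\tau_*,\qquad|\omega|<\omega_1,\qquad|m|<\delta^2,\qquad R\in\cF_j,\ \|R\|_j<\delta^2,
\]
where $\tau_*$ is a small constant chosen after $\delta$.

\begin{prop}\label{fluct}
There is a function $\widehat W$, holomorphic in $(\varphi,Y)\in\cD_{j-1}(2)$ and in the parameters
in $\mathcal P$, with the following properties. It depends on $\varphi$ through $P\varphi P$, is even
in $\tau$, belongs to $\cF_{j-1}$, and satisfies $\|\widehat W\|_{j-1,2}\le C$. For real data it is
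real and
\[
\widehat W(\varphi)=W(\varphi)-W(0)+\negl .
\]
Moreover, under the law proportional to $e^{-A(\varphi+\zeta)/\tau^2}d\zeta$ we have
$\|\varphi+\zeta\|\le C_0\|\varphi\|+C|\tau|\sqrt{K_j}+\negl$, except with negligible probability.
\end{prop}

\begin{proof}
We work on a slightly larger domain, which is shrunk in the last step.

\emph{A contraction.} Put
\[
\Psi(\Phi)=Q\Phi-\Gamma\nabla A(\Phi)=\omega\cT\Phi
-\Gamma\big[(\Delta_{\omega,Y}-\Delta_{\omega,Y^0})\Phi+2mK_j\Phi+\Phi^3+\nabla R\big].
\]
By lemma \ref{dirichlet} the norm $|\Phi|_*=\sum_{n\ge0}\omega_2^n\|\cT^n\Phi\|$ is equivalent to
$\|\Phi\|$, with a constant depending only on $\omega_2$. It satisfies
$|\cT\Phi|_*\le|\Phi|_*/\omega_2$. On the ball $\|\Phi\|\le r_j/4$, the Lipschitz constant of $\Psi$
for this norm is at most $|\omega|/\omega_2+C_2(\sqrt\eta+M\delta^2)$, where $C_2$ depends only on
$\omega_2$. We choose $\eta$, and later $\delta$, so that this is at most a number $\vartheta<1$
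depending only on $\omega_1,\omega_2$. Note that $\Psi(0)=0$.

\emph{The dynamics.} Let $dX=-X\,dt+\sqrt{2\Gamma}\,dB$ with $X_0=0$, and let $T=K_j$. The entries of
$X_t$ are independent with variance $O(1/K')$, and $e^tX_t$ is a martingale. By the Gaussian norm
bound and Doob's inequality on unit time intervals, the event
\[
\mathcal G=\Big\{\sup_{t\le T}\|X_t\|\le C\sqrt{K_j}\Big\}
\]
has negligible complement. On $\mathcal G$ we solve
\begin{equation}\label{ode}
\dot\psi=-\psi+\Psi(\Phi_t),\qquad\Phi_t=\varphi+\tau X_t+\psi_t,\qquad\psi_0=0 .
\end{equation}
As long as $\Phi_t$ stays in the ball,
$|\psi_t|_*\le\frac\vartheta{1-\vartheta}\sup_s|\varphi+\tau X_s|_*$. Hence
\begin{equation}\label{stay}
\|\Phi_t\|\le C_0\|\varphi\|+C|\tau|\sqrt{K_j}<r_j/4
\end{equation}
for $M$ large and $\tau_*$ small. So the solution exists up to time $T$ and is holomorphic in all the
data. Define
\[
F(\varphi)=\mathbb E\big[P\nabla A(\Phi_T)P\,\big|\,\mathcal G\big].
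\]
It satisfies $\|F\|\le Cr_{j-1}K'$. The law of $X$ and the event $\mathcal G$ are invariant under
$X\mapsto-X$ and under both symmetry groups. So $F$ is equivariant, odd in $\varphi$ and even in
$\tau$.

\emph{Real data.} The linear map $1-\Gamma\Delta_{\omega,Y}$ on the range of $Q$ has spectral radius
at most $\vartheta$, and it is symmetric for $\langle\cdot,\Gamma^{-1}\cdot\rangle$. Thus
$\Delta_{\omega,Y}\ge(1-\vartheta)\Gamma^{-1}$ there. The function $\Tr\Phi^4$ is convex. By
\eqref{chi}, and for $\delta$ small, the Hessian of $\zeta\mapsto A(\varphi+\zeta)$ is therefore at
least $c\Gamma^{-1}$ everywhere. In particular all moments of $\zeta$ are bounded by powers of $K_j$.
On $\mathcal G$, the process $\Phi_t-\varphi$ is the solution starting at $0$ of
\[
d\zeta=-\Gamma\nabla A(\varphi+\zeta)\,dt+\tau\sqrt{2\Gamma}\,dB .
\]
By convexity it approaches the stationary solution with the same noise at the rate $e^{-ct}$, in the
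norm $\langle\zeta,\Gamma^{-1}\zeta\rangle^{1/2}$. The stationary law is the one in the statement, so
\eqref{stay} proves the last assertion. Since $\nabla W$ is the stationary mean of $P\nabla AP$, we
also get $F=\nabla W+\negl$, uniformly in $\tau$.

\emph{Integration.} Put $\widehat W(\varphi)=\int_0^1\langle F(t\varphi),\varphi\rangle dt$. For real
data this is $W(\varphi)-W(0)+\negl$. The function
\[
\widehat W(\varphi+h)-\widehat W(\varphi)-\int_0^1\langle F(\varphi+th),h\rangle dt
\]
is holomorphic in all variables, bounded by a power of $K_j$, and negligible at real points. Its
domain is a product of balls invariant under complex conjugation. Let $p$ be a point of a smaller
concentric domain. The map $\xi\mapsto\operatorname{Re}p+\xi\operatorname{Im}p$ sends a fixed
rectangle around the segment $[-i,i]$ into the domain, and it sends real $\xi$ to real points. By the
two-constants theorem the function is negligible at $\xi=i$, that is at $p$. Cauchy's estimate in $h$
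now gives
\begin{equation}\label{FW}
\nabla\widehat W=F+\negl
\end{equation}
for complex data, and the bound on $\widehat W$ follows.
\end{proof}

\begin{rem}\label{variant}
Suppose that $\omega=0$, that $R$ does not depend on $a,b$, and that we fix a standard background with
$E\ge K_{j-1}$, where $j\ge0$. The same proof then applies when $P$ is the projection on any set of
basis vectors of $V_j$. One takes $Y^0=(E,0,0)$, so that $\cT=0$ and $\|\Gamma\|\le C_1/K'$. The
function $\widehat W$ is holomorphic in $\tau,m,R$ and in $\|\varphi\|<2r_{j-1}$. It is even in
$\varphi$ and invariant under changes of phase of the basis vectors.
\end{rem}

\subsection{The contribution of one slice}

Let $N=\widehat W_{\cH_j}-\widehat W_{\cH_{j-1}}$ be the difference between the effective actions for
the two ambient spaces. It represents the effect on $I_{j-1}$ of the modes which $\cH_{j-1}$ lacks.
Let $L$ be the ratio of the top levels of the two spaces. It equals $M$, except at the top scale where
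$M\le L<M^2$.

\begin{prop}\label{slice}
On $\mathcal P$ we have
\[
\|N\|_{j-1,2}\le C(|\tau|^2+\|R\|_j^2)+\negl,\qquad|w(N)|\le C(|\tau|^2+\|R\|_j)^2+\negl .
\]
For real data with $|\omega|\le\omega_*$,
\[
z(N)=-\tau^2(1-\omega^2)\log L+O\big(\tau^2(|m|+1/K')+(\tau^2+\|R\|_j)^2\big)+\negl .
\]
\end{prop}

\begin{proof}
$N$ is a bounded holomorphic function of $\tau^2$ and $R$. It suffices to examine its Taylor
coefficients of order zero and one in these variables.

\emph{Tree level.} At $\tau=0$, the solution of \eqref{ode} converges exponentially fast to the fixed
point $\zeta_*=\Psi(\varphi+\zeta_*)$, where $Q\nabla A=0$. So $\widehat W$ is the critical value
$A(\varphi+\zeta_*)$, up to a negligible error. Take $R=0$. The $n$-th Picard iterate for $\zeta_*$,
starting from $0$, is supported in the levels $\le K'/2+n$. For $n<K'/2$ it is thus the same in both
ambient spaces. The two fixed points therefore differ by a negligible amount. So do the two critical
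values, and also their derivatives with respect to $R$, which are $R\mapsto R(\varphi+\zeta_*)$. By
Cauchy's estimate, $N$ and $\partial_RN$ are negligible in $\cF_{j-1}$ at $\tau=0$, $R=0$. This
proves the first bound.

\emph{One loop.} Take $R=0$, $Y=\Yp$ and $\varphi\in\mathbb M(2)$, and write
$\Phi_T=\varphi+\zeta$. Then $\zeta$ vanishes at $\tau=0$, and $P\zeta P=0$. Hence
\[
P_2F(\varphi)P_2=P_2\nabla S_{\omega,m}(\varphi)P_2
+\mathbb E\big[P_2(\varphi\zeta^2+\zeta^2\varphi+\zeta^3)P_2\,\big|\,\mathcal G\big].
\]
The term of order $\tau^2$ which is linear in $\varphi$ is $\varphi t+t\varphi$. Here
$t=\mathbb E[P_2\zeta_1^2P_2|\mathcal G]$, and $\zeta_1=\partial_\tau\zeta$ at $\tau=0$,
$\varphi=0$. By $U(2)$ invariance, $t$ is a scalar $t_n$ on level $n$. In view of \eqref{FW}, the
order $\tau^2$ contributes $\tau^2\Tr t\varphi^2$ to the quadratic part of $\widehat W$. This adds
nothing to $w$, which proves the second bound, and it adds $\tau^2(t_2-t_0)/2$ to $z$.

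To compute the latter we may take $m=0$, at the cost of $O(\tau^2|m|)$. Up to a negligible error,
$\zeta_1$ is then Gaussian with covariance $(Q\Delta_\omega Q)^{-1}$. So
$t_{|\alpha|}=\sum_\beta G_{\alpha\beta}$, where $\beta$ runs over the basis of
$\cH^\sharp\ominus I_{j-1}$ and
\[
G_{\alpha\beta}=(\mathsf E_\alpha+\mathsf E_\beta)^{-1}
\big(e_{\alpha\beta},(1-\mathsf T)^{-1}e_{\alpha\beta}\big),\qquad
\mathsf T=\omega D^{-1/2}QHQD^{-1/2}.
\]
Here $e_{\alpha\beta}$ is a matrix unit and the scalar product is the Hilbert-Schmidt one. By
\eqref{HD}, $\mathsf T$ has norm at most $\omega_*$ for this scalar product. Odd powers of $\mathsf T$
do not contribute. Since $|\alpha|\le2$, we have $\|\mathsf T^2e_{\alpha\beta}\|_2\le C/K'$, so the
powers $\ge4$ contribute $O(K'^{-3})$. The powers $0$ and $2$ give
\[
G_{\alpha\beta}=\frac1{|\beta|}-\frac{|\alpha|+2+2\mu}{|\beta|^2}
+\omega^2\sum_i\frac{(2\alpha_i+1)\beta_i}{|\beta|^3}+O(K'^{-3}),
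\]
with a further error $O(K'^{-2})$ on the two extreme levels of $\beta$. Level $n$ has $n+1$ states,
and the mean of $\beta_i$ on it is $n/2$. So $(t_2-t_0)/2=-(1-\omega^2)\sum_n\frac1n+O(1/K')$, the sum
being over the levels of $\cH^\sharp\ominus I_{j-1}$. Subtracting the two values gives the formula
for $z(N)$.
\end{proof}

\section{The renormalization group}\label{s4}

\subsection{One step}

Let $s=(\ell,\omega,m,R)$ be a state at scale $j\ge1$. Evaluate $N$ at $\tau=\sqrt u$, and let
$\mathsf m,z,w,g$ be the coefficients of $\Pi N$ at scale $j-1$. Define $\kappa>0$ and
$s'=(\ell',\omega',m',R')$ by
\begin{gather*}
\kappa^2=\frac{1+z}{1+g},\qquad e^{\ell'}=u\,\frac{1+g}{(1+z)^2},\qquad
\omega'=\frac{\omega+w}{1+z},\qquad m'=\frac{Mm+\mathsf m}{1+z},\\
R'(\Phi,Y)=\frac{1+g}{(1+z)^2}\,(\cL R+N-\Pi N)(\kappa\Phi,Y).
\end{gather*}
Then $R'\in\cF_{j-1}$ is real and $\Pi R'=0$. In a standard background in $\cY_{j-1}(1)$ we have
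\begin{equation}\label{resc}
e^{-\ell}\,(S_{\omega,m}+R+N)(\kappa\Phi)=e^{-\ell'}\,(S_{\omega',m'}+R')(\Phi)
\end{equation}
for $\Phi\in\mathbb M(K_{j-1})$ with $\|\Phi\|<r_{j-1}$. If $s$ is self-dual, then $\Psi$ and $N$ do
not depend on $a,b$. In that case $w=0$, $\omega'=0$, and $R'$ does not depend on $a,b$.

Write $x'=\mathsf Mx+f(x,R)$ with $\mathsf M=\operatorname{diag}(1,1,M)$. We use the maximum norm on
$\mathbb R^3$.

\begin{lemma}\label{step}
On the set of states, $\kappa=1+O(u)$ and
\begin{align}
|f|&\le Cu,&\|R'\|_{j-1}&\le\tfrac14\|R\|_j+Cu,\label{b0}\\
|df|&\le C\big(u|dx|+\lambda^{3/4}\|dR\|_j\big),&\|dR'\|_{j-1}&\le\tfrac12\|dR\|_j+Cu|dx|.\label{b1}
\end{align}
Moreover, with $\ell$ and $m$ fixed in the second bound,
\begin{equation}\label{b2}
z\le-cu,\qquad|dw|\le C\big(\lambda^{3/2}|d\omega|+\lambda^{3/4}\|dR\|_j\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\lambda^{3/2}\ll u$, proposition \ref{slice} gives $\|N\|_{j-1,2}\le Cu$,
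$|w|\le C\lambda^{3/2}$ and $z\le-cu$. The first two bounds persist when $\omega$ and $m$ move in
complex discs of fixed radius, and when $|\tau^2-u|\le u/2$. By Cauchy's estimate, the derivatives of
$N$ in $x$ are $O(u)$, and $\partial_\omega w=O(\lambda^{3/2})$. Similarly $\partial_RN$ is
$O(\|R\|_j)+\negl$ at $\tau=0$, and it changes by $O(u)$ at $\tau^2=u$. So it is $O(\lambda^{3/4})$.
The lemma follows from these bounds and corollary \ref{contract}. The dependence on $\kappa$ is
controlled because $\cL R$ and $N$ are bounded on the larger domain $\cD_{j-1}(2)$.
\end{proof}

In particular $\|R'\|_{j-1}\le\lambda^{3/4}$, so that $s'$ is a state as soon as $x'\in\cB$.

\begin{prop}\label{consist}
Suppose that $x'\in\cB$, and let $Y\in\cY_{j-1}(1)$ be standard. Let $P$ be the projection on
$I_{j-1}$. The law of $P\Phi P$ under $\nu_j[s]$ and the law of $\kappa P\Phi P$ under
$\nu_{j-1}[s']$ are at negligible distance in total variation.
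\end{prop}

\begin{proof}
Let $\varepsilon>0$ be a small constant. Let $\nu'$ be the probability measure on the Hermitian
matrices of $\cH_{j-1}$ with density proportional to
\[
\mathbf 1\{\|P\Phi P\|\le\varepsilon r_{j-1}\}\,e^{-(A(\Phi)+N(\Phi))/u}.
\]
Under $\nu'$, the density of $\varphi=P\Phi P$ on the ball $\|\varphi\|\le\varepsilon r_{j-1}$ is
proportional to $e^{-(W_{\cH_{j-1}}+N)/u}$. By proposition \ref{fluct} it is proportional to
$e^{-W_{\cH_j}/u}$, up to a factor $1+\negl$. The latter is the density of $\varphi$ under
$\nu_j[s]$, and lemma \ref{large} shows that this measure is concentrated on the ball. So the two laws
of $\varphi$ are at negligible distance.

Next consider the set where $\|P\Phi P\|\le\varepsilon r_{j-1}$ and $\|\Phi\|\le r_{j-1}/8$. Its
complement is negligible for $\nu'$, by the last assertion of proposition \ref{fluct}. It is also
negligible for the image of $\nu_{j-1}[s']$ under $\Phi\mapsto\kappa\Phi$, by lemma \ref{large}. On
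this set the two measures have proportional densities, by \eqref{resc}.
\end{proof}

\subsection{Trajectories}

We extend the step to all $x\in\mathbb R^3$ by evaluating $f$ and $R'$ at the point of $\cB$ nearest
to $x$. A \emph{trajectory} with cutoff $\Lambda$ is a sequence $s_J,s_{J-1},\dots,s_0$ obtained by
iterating the extended step from some $x_J\in\mathbb R^3$ and $R_J=0$. We write $\kappa_i$ for the
factor in the step from $i$ to $i-1$. The trajectory is \emph{regular down to $j$} if $x_i\in\cB$ for
all $i\ge j$. It is \emph{self-dual} if $\omega_J=0$, and this property then propagates to all scales.
Along any trajectory, \eqref{b0} gives
\begin{equation}\label{mass}
|m_{i+1}|\le(|m_i|+C\lambda^{0.99})/M .
\end{equation}

The measure $\nu_J[s_J]$ has no remainder. In the background $\Yp$ it is a measure of the form
\eqref{bare}.

\begin{cor}\label{marginal}
Consider a trajectory which is regular down to $j<J$, and a standard background in $\cY_j(1)$. Let
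$\varphi$ be the compression to $I_j$ of $\Phi/(\kappa_J\cdots\kappa_{j+1})$, where $\Phi$ has law
$\nu_J[s_J]$. The law of $\varphi$ is within $Ce^{-cK_j}$, in total variation, of the marginal of
$\nu_j[s_j]$ on $I_j$. Moreover $\|\varphi\|>t$ has probability at most $Ce^{-ct}$ for $t\ge K_j$. In
particular the moments of any fixed order of the two laws differ by a negligible amount.
\end{cor}

\begin{proof}
Sum proposition \ref{consist} over the steps. For the tail, apply the result at a scale
$i\in[j,J]$, and use lemma \ref{large} together with
$(\kappa_i\cdots\kappa_{j+1})^{-1}\le M^{(i-j)/2}$. This shows that $\|\varphi\|>K_i$ has probability
at most $Ce^{-cK_i}$, which covers $t\le K_J$. For $t>K_J$, use the moment bounds of lemma
\ref{large} at scale $J$.
\end{proof}

\begin{lemma}\label{cone}
(a) Let $s,\tilde s$ be two trajectories with top scales $J\le\tilde J$. Put
$d_j=|x_j-\tilde x_j|$. Put $e_j=0$ for $j\le J$ if the cutoffs are equal, and
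$e_j=(3/4)^{J-1-j}$ for $j<J$ otherwise. Then
\[
\|R_j-\tilde R_j\|_j\le\lambda^{0.9}d_j+e_j,\qquad d_j\le(1+\lambda^{1/2})(d_{j-1}+e_j).
\]
(b) For a fixed cutoff, $x_J\mapsto x_j$ is a homeomorphism of $\mathbb R^3$. It restricts to a
homeomorphism of the plane $\omega=0$.
\end{lemma}

\begin{proof}
Let $\rho_j=\|R_j-\tilde R_j\|_j$. By \eqref{b1},
\[
\rho_{j-1}\le\tfrac12\rho_j+\lambda^{0.95}d_j,\qquad
d_{j-1}\ge(1-\lambda^{0.95})d_j-\lambda^{0.7}\rho_j .
\]
The first bound of (a) holds at the highest scale considered. Suppose that it holds at $j$. Then
$d_{j-1}\ge(1-2\lambda^{0.95})d_j-\lambda^{0.7}e_j$, which gives the second bound. It follows that
\[
\rho_{j-1}\le(\tfrac12\lambda^{0.9}+\lambda^{0.95})d_j+\tfrac12e_j
\le\lambda^{0.9}d_{j-1}+\tfrac34e_j ,
\]
which is the first bound at $j-1$.

For (b), the map is $\mathsf M^{J-j}$ plus a bounded continuous map. It is onto by Brouwer's theorem,
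and the same holds in the plane $\omega=0$. By (a) it is injective with a Lipschitz inverse.
\end{proof}

\section{Asymptotic safety}\label{s5}

The bound \eqref{b0} controls the coupling only for about $1/\lambda$ steps. To go further we need a
quantity which is almost conserved.

\subsection{The Ward identity}

\begin{lemma}\label{ward}
Let $\langle\cdot\rangle$ be the expectation for the weight
$\exp(-\frac1u(\Tr E\Phi^2+\frac14\Tr\Phi^4))$ on Hermitian matrices of finite size, with $E$ real and
diagonal. Let $1,2,3,4$ label basis vectors with distinct values of $E$, and let
$\mathsf F=\Phi_{12}\Phi_{23}\Phi_{34}\Phi_{41}$. Then
\begin{multline*}
\frac{E_2-E_4}u\,\langle\mathsf F\rangle
=\frac{\langle|\Phi_{12}|^2|\Phi_{34}|^2-|\Phi_{14}|^2|\Phi_{23}|^2\rangle}{E_3-E_1}\\
+\frac{\langle\Phi_{11}\Phi_{23}\Phi_{34}\Phi_{42}-\Phi_{22}\Phi_{13}\Phi_{34}\Phi_{41}\rangle}{E_2-E_1}
+\frac{\langle\Phi_{44}\Phi_{12}\Phi_{23}\Phi_{31}-\Phi_{11}\Phi_{42}\Phi_{23}\Phi_{34}\rangle}{E_4-E_1}.
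\end{multline*}
\end{lemma}

\begin{proof}
By continuity we may assume that $E_1$ is a simple eigenvalue. Integrate
$\Phi_{23}\Phi_{34}\Phi_{41}$ by parts in $\Phi_{21}$, and $\Phi_{12}\Phi_{23}\Phi_{34}$ in
$\Phi_{14}$. The difference of the two identities is
\[
(E_2-E_4)\langle\mathsf F\rangle+\sum_n\big\langle(\Phi^2)_{1n}\Phi_{n2}\Phi_{23}\Phi_{34}\Phi_{41}
-(\Phi^2)_{n1}\Phi_{12}\Phi_{23}\Phi_{34}\Phi_{4n}\big\rangle=0 .
\]
The term $n=1$ vanishes. For the other terms we use the invariance of $d\Phi$ and $\Tr\Phi^4$ under
conjugation. It gives
\[
(E_n-E_p)\langle(\Phi^2)_{pn}\,G\rangle=u\langle\delta_{np}G\rangle
\]
for any polynomial $G$, where $\delta_{np}$ is the derivation $\Phi\mapsto[e_{np},\Phi]$. It replaces
a row index $n$ by $p$ with a plus sign, and a column index $p$ by $n$ with a minus sign. For
$n\notin\{1,2,3,4\}$, both parts of the $n$-th term equal
$u\langle\mathsf F-\Phi_{n2}\Phi_{23}\Phi_{34}\Phi_{4n}\rangle/(E_n-E_1)$, and they cancel. For
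$n=2,3,4$ the same cancellation takes place, but the index $n$ occurs once more in each monomial.
These further occurrences give the three fractions.
\end{proof}

The identity involves only four rows and columns, and it is homogeneous in $\Phi$. It therefore
determines the bare coupling from the state at any scale.

\begin{prop}\label{conserved}
There are functions $\cI_j$ of the self-dual states at scale $j$, independent of the cutoff, with
$|\cI_j|\le\lambda^{1/2}$ and $|d\cI_j|\le C(|dx|+\|dR\|_j)$, such that every self-dual trajectory
which is regular down to $j<J$ satisfies
\[
\ell_J=\ell_j+\cI_j(s_j)+O(1/K_j).
\]
\end{prop}

\begin{proof}
Write $K=K_j$ and $u=u_j$. Choose four basis vectors $1,2,3,4$ of level at most $2$. Let $E$ equal
$n\eta K/10$ on the vector $n$, equal $\eta K/2$ on the rest of $V_j$, and equal $\mathsf E$ outside
$V_j$. This is a standard background in $\cY_j(1)$, and $E\ge K_{j-1}$.

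Apply remark \ref{variant} to the corner spanned by the four vectors. When $\tau$, $m$ and $R$ vanish,
$\zeta=0$ solves \eqref{ode} and $\widehat W=\Tr E\varphi^2+\frac14\Tr\varphi^4$. For the state $s_j$,
let $q_{np}$ be the coefficient of $\varphi_{np}\varphi_{pn}$ in $\widehat W$, and $q$ that of
$\varphi_{21}\varphi_{32}\varphi_{43}\varphi_{14}$. By Cauchy's estimate,
$q_{np}=E_n+E_p+O(\lambda^{3/4}K)$ and $q=1+O(\lambda^{3/4})$. The derivatives of $q_{np}/K$ and $q$
with respect to the state are bounded. Put
\[
\cI_j=\log\bigg|\frac{q\,(E_1-E_3)(E_2-E_4)}{q_{14}q_{23}-q_{12}q_{34}}\bigg| .
\]
The fraction equals $1$ when $q_{np}=E_n+E_p$ and $q=1$. This gives the bounds on $\cI_j$.

By lemma \ref{large} and remark \ref{variant}, the moments of the corner under $\nu_j[s_j]$ are, up
to negligible errors, those of $e^{-\widehat W/u}d\varphi$ on a ball of radius $c\sqrt K$. On this
ball $\widehat W\ge cK\|\varphi\|^2$. Put $\varphi=\sqrt{u/K}\,\xi$ and $h=u/K^2$. Then
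$\widehat W/u$ is a positive quadratic form in $\xi$, plus $h$ times a bounded quartic form, plus
$O(h^2\|\xi\|^6)$. This is a Laplace integral in dimension $16$. By the phase invariance, the
off-diagonal entries are independent for the quadratic form. We obtain
\[
\langle|\varphi_{12}|^2|\varphi_{34}|^2\rangle=\frac{u^2(1+O(h))}{q_{12}q_{34}},\quad
\langle|\varphi_{14}|^2|\varphi_{23}|^2\rangle=\frac{u^2(1+O(h))}{q_{14}q_{23}},\quad
\langle\mathsf F\rangle=-\frac{u^3q\,(1+O(h))}{q_{12}q_{23}q_{34}q_{14}} .
\]
The other monomials of lemma \ref{ward} have zero Gaussian mean, so their expectations are
$O(hu^2/K^2)$.

By corollary \ref{marginal}, these are also the moments of the rescaled field under $\nu_J[s_J]$, up
to negligible errors. Lemma \ref{ward} holds for that measure, with coupling $u_J$ and with
$E+m_JK_J$ in place of $E$. Substituting the moments gives $u_J=u\,e^{\cI_j}(1+O(h))$.
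\end{proof}

\begin{cor}\label{selfdual}
Let $j\le J$, $|\ell-\log\lambda|\le\frac1{200}|\log\lambda|$ and $|m|\le\lambda^{3/4}$. The self-dual
trajectory with $x_j=(\ell,0,m)$ is regular down to $j$, and $|\ell_J-\ell|\le1$.
\end{cor}

\begin{proof}
Keep $m$ fixed and let $\ell$ vary in $\mathbb R$. By \eqref{mass}, $|m_i|\le\lambda^{3/4}$ for all
$i\ge j$. Let $\mathcal J$ be the interval with center $\log\lambda$ and radius
$\frac1{150}|\log\lambda|$, and suppose that $\ell_J\in\mathcal J$. If the trajectory is regular down
to $i>j$, then $|\ell_i-\ell_J|\le1$ by proposition \ref{conserved}, and $x_{i-1}\in\cB$ by
\eqref{b0}. By induction it is regular down to $j$, and $|\ell-\ell_J|\le1$.

The map $\ell\mapsto\ell_J$ is continuous and at bounded distance from the identity. So it sends some
interval into $\mathcal J$, with endpoints going to the two endpoints of $\mathcal J$. By what we
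have just shown, this interval contains all points of $\mathcal J$ at distance more than $1$ from its
ends.
\end{proof}

\subsection{The flow for arbitrary frequency}

For each cutoff, lemma \ref{cone} provides a unique trajectory $s$ with
\begin{equation}\label{rencond}
x_0=(\log\lambda,\omega_0,0).
\end{equation}
Let $s^{(j)}$ be the self-dual trajectory with the same cutoff which passes through $(\ell_j,0,m_j)$
at scale $j$. Let $B_j$ be the value of $\ell$ at its top scale. Note that $B_J=\ell_J$.

\begin{prop}\label{flow}
The trajectory $s$ is regular down to $0$. We have $|\ell_j-\log\lambda|\le C$ for all $j\le J$, and
for $j<J$
\begin{equation}\label{decay}
(1+cu_{j+1})|\omega_{j+1}|\le|\omega_j|,\qquad
|B_{j+1}-B_j|\le C\big(|\omega_j|-|\omega_{j+1}|\big)+C/K_j .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{mass}, $|m_j|\le C\lambda^{0.99}$ for all $j$. Suppose that
$|\ell_i-\log\lambda|\le\frac1{300}|\log\lambda|$ for $i\le j$, and that \eqref{decay} holds for
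$i<j$. Then $|\omega_j|\le|\omega_0|$. By \eqref{b0}, $x_{j+1}\in\cB$, and corollary \ref{selfdual}
applies to $s^{(j)}$ and to $\bar s=s^{(j+1)}$. Write $u=u_{j+1}$ and $\omega=\omega_{j+1}$.

At scale $j+1$, the points $x$ and $\bar x$ differ only by $\omega$. So lemma \ref{cone} gives
$\|R_{j+1}-\bar R_{j+1}\|_{j+1}\le\lambda^{0.9}|\omega|$. The coefficient $w$ vanishes for $\bar s$.
By \eqref{b2} it satisfies $|w|\le C\lambda^{3/2}|\omega|$ for $s$. Since
$\omega_j=(\omega+w)/(1+z)$ and $z\le-cu$, we obtain the first bound in \eqref{decay}.

By \eqref{b1},
\[
|\ell_j-\bar\ell_j|+|m_j-\bar m_j|\le Cu|\omega| .
\]
In particular $\bar s$ is regular down to $j$. The trajectories $\bar s$ and $s^{(j)}$ are both
self-dual, and their points at scale $j$ are at distance at most $Cu|\omega|$. By lemma \ref{cone}, so
are their remainders. Proposition \ref{conserved} now gives
\[
|B_{j+1}-B_j|\le Cu|\omega|+C/K_j .
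\]
Together with the first bound in \eqref{decay}, this is the second one.

The second bound telescopes to $|B_{j+1}-B_0|\le C$. Since $|B_i-\ell_i|\le1$, we get
$|\ell_{j+1}-\log\lambda|\le C$, with a constant independent of $j$ and $\lambda$. For small $\lambda$
this closes the induction.
\end{proof}

\begin{rem}
To leading order, proposition \ref{slice} says that
$d\omega/d\log K=-u\,\omega(1-\omega^2)$. This is the one-loop flow of $\Omega$ found in
\cite{GWbeta}. The variation of $\ell$ is of the same order $u|\omega|$ as that of $\omega$, and this
is why it is bounded.
\end{rem}

\section{The ultraviolet limit}\label{s6}

We now prove theorem \ref{main}. For the trajectory \eqref{rencond}, put
\[
\lambda_\Lambda=u_J,\qquad\omega_\Lambda=\omega_J,\qquad\sigma_\Lambda=m_JK_J,\qquad
Z_\Lambda=\lambda(\kappa_1\cdots\kappa_J)^2/u_J .
\]
Then $\mathbf P_\Lambda$ is the law of $\phi=\Phi/(\sqrt\lambda\,\kappa_1\cdots\kappa_J)$ under
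$\nu_J[s_J]$, in the background $\Yp$.

\subsection{Convergence}

Apply lemma \ref{cone} to the trajectories for two cutoffs. Here $d_0=0$, and $e_j\to0$ for each fixed
$j$ as the cutoffs tend to infinity. So $s_j$ and $\kappa_j$ converge as $\Lambda\to\infty$, and
$\nu_j[s_j]$ converges in total variation. By corollary \ref{marginal}, the marginal of
$\mathbf P_\Lambda$ on $I_j$ is within $Ce^{-cK_j}$ of a convergent family. Since $j$ is arbitrary,
the law of $P_k\phi P_k$ is Cauchy in total variation for every $k$. The limits are consistent and
define a measure $\mathbf P$ on infinite Hermitian matrices.

The tail bound of corollary \ref{marginal}, and lemma \ref{large} for the highest levels, give
\[
\mathbf E_\Lambda|\phi_{\alpha\beta}|^p\le C_{p,\lambda}(1+|\alpha|+|\beta|)^{2p}
\]
uniformly in $\Lambda$. Hence $\mathbf P$ is carried by polynomially bounded matrices. All moments
converge, with uniform polynomial bounds, and therefore as tempered distributions. This proves (i).

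\subsection{The bare parameters}

By proposition \ref{flow}, $\lambda/C\le u_j\le C\lambda$ and
$|\omega_j|\le|\omega_0|(1+c\lambda)^{-j}$. Since $K_0^\lambda$ is bounded, this gives the bound on
$\omega_\Lambda$. By \eqref{decay} and proposition \ref{conserved}, for every $j<J$,
\[
\log\lambda_\Lambda=B_J=\ell_j+\cI_j(s^{(j)}_j)+O\big(|\omega_j|+1/K_j\big).
\]
For fixed $j$, the pair $(\ell_j,m_j)$ converges as $\Lambda\to\infty$. By lemma \ref{cone}, so does
the state $s_j^{(j)}$. The oscillation of $\log\lambda_\Lambda$ at infinity is thus
$O((1+c\lambda)^{-j}+1/K_j)$ for every $j$. It vanishes, which proves (ii).

\subsection{Non-triviality}

By corollary \ref{marginal}, it suffices to compute the moments of $\phi=\Phi/\sqrt\lambda$ under
$\nu_0[s_0]$, uniformly in $\Lambda$. The error $e^{-cK_0}$ is smaller than any power of $\lambda$.

We have $u_0=\lambda$ and $m_0=0$, and \eqref{b0} gives $\|R_0\|_0\le C\lambda$. Let $R^{(2)}$ be the
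quadratic part of $R_0$. Then $|R^{(2)}(\phi)|\le\lambda K_0^C\|\phi\|^2$, and for all Hermitian
$\Phi$
\[
|R_0(\chi_0(\Phi))-R^{(2)}(\Phi)|\le\lambda K_0^C\|\Phi\|^4 .
\]
The law of $\phi$ is therefore proportional to $e^{-U}d\gamma$. Here $\gamma$ is the Gaussian measure
on $\cH_0$ with action $\frac12\langle\phi,\Delta_{\omega_0}\phi\rangle+R^{(2)}(\phi)$, and
\[
U=\tfrac\lambda4\Tr\phi^4+O(\lambda^2K_0^C\|\phi\|^4).
\]
Recall that $K_0=O((\log\lambda)^2)$. Thus $U\ge0$ for small $\lambda$, and
$|e^{-U}-1+U|\le U^2/2$. Let $\mathsf C$ be the covariance of $\gamma$. By Wick's theorem, the second
and fourth cumulants of $\langle f,\phi\rangle$ are
\[
\langle f,\mathsf Cf\rangle+O(\lambda K_0^C)\qquad\text{and}\qquad
-6\lambda\Tr(\mathsf Cf)^4+O(\lambda^2K_0^C).
\]
Up to $O(\lambda K_0^C)$, $\mathsf C$ is the inverse of $\Delta_{\omega_0}$ on $\mathbb M(K_0)$. If
$f\in\mathbb M(k)$, the Neumann series in $\omega_0$ for this inverse applied to $f$ agrees with the
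one for $\Delta_{\omega_0}^{-1}f$ through order $K_0-k$. The difference is thus negligible. This
proves the two formulas of (iii). The measure is even, and for any fixed $f\ne0$ the fourth cumulant
is strictly negative when $\lambda$ is small. The proof of theorem \ref{main} is complete.\qed

\section*{Conclusion and outlook}
\addcontentsline{toc}{section}{Conclusion and outlook}

The four-dimensional Grosse-Wulkenhaar model exists without cutoff, as a non-Gaussian measure, for
every frequency and small coupling. It is a limit of actions of the original form, with four bare
parameters, and its flow ends at the self-dual point with a finite coupling. Several questions
remain open.

We have identified the Schwinger functions with perturbation theory only at leading order. We have not
proved that the renormalized series, whose terms are the amplitudes of \cite{KRV}, is asymptotic to
all orders or Borel summable. The holomorphy of each step in the coupling should be useful for this.

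Our threshold $\lambda_*$ is small, and it is not uniform as $\Omega\to0$ or $\theta\to\infty$. It
would be interesting to recover the exact planar solution \cite{GHW} as a limit of the measures
constructed here, and to find the largest coupling for which they exist.

Finally, the oscillator term breaks translation invariance, and no reconstruction in Minkowski space
is claimed. On the other hand, sections \ref{s2} to \ref{s4} make no use of integrability. They may
apply to other just renormalizable matrix field theories, provided that the flow of the marginal
couplings can be bounded.

\end{document}
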